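\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.4in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{cnv}[thm]{Convention}
\newtheorem{exm}[thm]{Example}
\newtheorem{rec}[thm]{Recollection}
\newtheorem{qst}[thm]{Question}
\newtheorem{prb}[thm]{Problem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\Ah}{\widehat{A}}
\newcommand{\rdim}{\operatorname{rdim}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Heis}{\mathrm{Heis}}
\newcommand{\BSO}{\mathrm{BSO}}
\newcommand{\BSTop}{\mathrm{BSTop}}
\newcommand{\bp}{\mathrm{bP}}

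\title{On Hirzebruch's prize question}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In 1992, Hirzebruch asked for a $24$-dimensional string manifold with Witten genus $\Delta\cdot(j-744)$, and for an action of the Monster group on it. Mahowald and Hopkins constructed such a manifold, leaving open the existence of the action.

In this paper, we show that the action does not exist. The Monster cannot act nontrivially, even by homeomorphisms, on any connected manifold with this Witten genus. The obstruction is a congruence at the prime $13$.

More generally, for every finite group $G$ and odd prime $p$, we determine the least dimension of a connected, effective $G$-manifold on which some Chern number of equivariant bundles is prime to $p$. It is twice the essential $p$-dimension of $G$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

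\section{Introduction}

Call a smooth, closed, connected, spin $24$-manifold $X$ a \emph{prize manifold} if
\[ p_1(X)=0,\qquad \Ah(X)=1,\qquad \Ah(X,T_\CC)=0. \]
Write $\M$ for the Monster group. The following problem is due to Hirzebruch \cite[pp.~86--87]{HBJ}.

\begin{prb}\label{prb:main}
Is there a prize manifold? Is there one on which $\M$ acts nontrivially by diffeomorphisms?
\end{prb}

The motivation is that a prize manifold satisfies
\[ q^{-1}\,\Ah\Big(X,\bigotimes_{i\ge1}S_{q^i}T_\CC\Big)=j-744=q^{-1}+196884\,q+\cdots. \]
This is the graded dimension of the moonshine module. An action of $\M$ would turn each coefficient into a virtual representation, and so might give a geometric construction of moonshine.

Mahowald and Hopkins constructed a prize manifold \cite{MH}. The second question appears among the open problems of Borcherds \cite{Borcherds} and Gannon \cite{Gannon}. One difficulty is that the problem places no bound on the Betti numbers of $X$, and every finite group acts freely on some connected $24$-manifold.

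Burklund and Senger \cite{BS} used the Witten genus in this dimension to find an exceptional constraint on the geography of $11$-connected $24$-manifolds. In this paper, we find a constraint on the geography of $24$-manifolds with Monster symmetry. It answers the second half of Problem~\ref{prb:main} in the negative.

\begin{thm}[Proven in Section~\ref{sec:red}]\label{thm:main}
Let $X$ be a smooth, closed, connected, oriented $24$-manifold on which $\M$ acts nontrivially by homeomorphisms. Then every Pontryagin number of $X$ is divisible by $13$, and
\[ \Ah(X,T_\CC)-24\,\Ah(X)\in 13\,\Z_{(13)}. \]
In particular, every action of $\M$ on a prize manifold is trivial.
\end{thm}

Theorem~\ref{thm:main} suggests a question about arbitrary finite groups.

\begin{qst}\label{qst:general}
If a finite group acts effectively on a connected manifold which has a characteristic number prime to $p$, how large must the dimension be?
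\end{qst}

For elementary abelian $p$-groups this was answered by Conner and Floyd \cite{CF}, who showed that such an action has a fixed point. The tangent space at that point is then a faithful representation. For nonabelian $p$-groups there need not be a fixed point (Example~\ref{exm:nofix}). We show that the resulting bound on the dimension holds regardless.

Let $\rdim(P)$ denote the least dimension of a faithful complex representation of $P$. An \emph{equivariant Chern number} of a closed, oriented $G$-manifold $X$ is an integer
\[ \int_X c_{i_1}(E_1)\cdots c_{i_l}(E_l), \]
where the $E_i$ are $G$-equivariant complex vector bundles. Up to sign, Pontryagin numbers are examples.

\begin{thm}[Proven in Section~\ref{sec:general}]\label{thm:general}
Let $G$ be a finite group, $p$ an odd prime dividing $|G|$, and $P$ a Sylow $p$-subgroup. Consider closed, connected, oriented manifolds with a smooth, effective, orientation-preserving $G$-action. The least dimension of such a manifold with an equivariant Chern number prime to $p$ is $2\rdim(P)$.
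\end{thm}

By a theorem of Karpenko and Merkurjev \cite{KM}, the integer $\rdim(P)$ is the essential $p$-dimension of $G$ over $\CC$.

\begin{rmk}
To our knowledge, Theorem~\ref{thm:main} and the nonabelian case of Theorem~\ref{thm:general} are new. The closest earlier work is as follows.
\begin{itemize}
\item Characteristic numbers of actions of abelian $p$-groups were studied by Conner--Floyd \cite{CF} and tom Dieck \cite{tD}. Haution \cite{Haution} studied related fixed point theorems for varieties.
\item For smooth projective varieties, the lower bound in Theorem~\ref{thm:general} can be deduced from \cite{KM}, since a Chern number prime to $p$ gives a zero-cycle of degree prime to $p$ on every twisted form (cf.\ \cite{DR}). That deduction is not available for manifolds, and our proof does not use the theorem of \cite{KM}. We do borrow their choice of a minimal basis of central characters. Our use of $K$-theory is modeled on Karpenko's work on Severi--Brauer varieties \cite{Karpenko}.
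\item The action on cohomology used in Section~\ref{sec:loc} is familiar from Quillen's work on extraspecial groups \cite{Quillen}.
\end{itemize}
\end{rmk}

The role of the prime $13$ can be explained as follows. The Sylow $13$-subgroup of $\M$ is nonabelian, so its smallest faithful real representation has dimension $26$, just more than $24$. At the same time $24=2(13-1)$ is the first dimension in which $13$ divides the denominator of the $\Ah$-class. This denominator affects only the constant term of the Witten genus. A $24$-manifold with Monster symmetry therefore has a Witten genus which is constant modulo $13$, whereas $\Delta\cdot(j-744)=1-24q+\cdots$.

\begin{rmk}
Connectedness is needed in Theorem~\ref{thm:main}: one could let $\M$ act trivially on a prize manifold and add a disjoint copy of $\M\times S^{24}$. We do not decide whether the moonshine module is the equivariant index of a disconnected manifold, or of a manifold of higher dimension. We also leave open the $2$-primary analog of Theorem~\ref{thm:general}, although Theorem~\ref{thm:heis} treats Heisenberg groups at all primes.
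\end{rmk}

\subsection{An outline of the paper}
In Section~\ref{sec:witten}, we extract from the Witten genus a condition on Pontryagin numbers. In Section~\ref{sec:red}, we reduce Theorem~\ref{thm:main} to a statement about the equivariant cohomology of Heisenberg groups, which we prove in Section~\ref{sec:loc}. Section~\ref{sec:general} contains the proof of Theorem~\ref{thm:general}; it can be read independently of Sections~\ref{sec:witten}--\ref{sec:loc}. Section~\ref{sec:app} gives further applications.

\section{The Witten genus of $24$-manifolds}\label{sec:witten}

In this section, we show that a prize manifold has a Pontryagin number prime to $13$.

\begin{rec}
Let $X$ be a closed string $24$-manifold. By \cite[pp.~85--86]{HBJ}, its Witten genus is
\[ \phi_W(X)=\Ah(X)\,(E_4^3-744\Delta)+\Ah(X,T_\CC)\,\Delta. \]
The theta series of the Leech lattice is $\vartheta=E_4^3-720\Delta$, so we may rewrite this as
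\begin{equation}\label{eq:leech}
\phi_W(X)=\Ah(X)\,\vartheta+\big(\Ah(X,T_\CC)-24\,\Ah(X)\big)\Delta.
\end{equation}
The string orientation of $\mathrm{tmf}$ implies that $\Ah(X,T_\CC)$ is divisible by $24$; see \cite[Section 3.1]{BS}.
\end{rec}

\begin{prop}\label{prop:integral}
For closed, oriented $24$-manifolds, $\Ah(X,T_\CC)-24\,\Ah(X)$ is a $\Z_{(13)}$-linear combination of Pontryagin numbers.
\end{prop}

\begin{proof}
Let $\pm x_1,\dots,\pm x_{12}$ be the formal Chern roots of $T_\CC$. The number in question is
\[ \int_X \big(\ch(T_\CC)-24\big)\prod_i\frac{x_i/2}{\sinh(x_i/2)}. \]
We have
\[ \ch(T_\CC)-24=\sum_{k\ge1}\frac{2}{(2k)!}\sum_i x_i^{2k}. \]
Only the terms with $k\le6$ matter, and $12!$ is prime to $13$. Since this class has no constant term, the $\Ah$-class enters only through cohomological degree $20$. Now
\[ \frac{\sinh(x/2)}{x/2}=\sum_{k\ge0}\frac{x^{2k}}{4^k(2k+1)!} \]
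has constant term $1$ and $13$-integral coefficients through $x^{10}$. The same is therefore true of its inverse. Thus the integrand is a symmetric polynomial in the $x_i^2$ with coefficients in $\Z_{(13)}$.
\end{proof}

For a prize manifold this number is $-24$, which gives the following.

\begin{cor}\label{cor:unit}
Every prize manifold has a Pontryagin number prime to $13$.
\end{cor}

\section{Reduction to equivariant cohomology}\label{sec:red}

In this section, we deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:heis} below. We write $H^*_P(X)$ for the cohomology of the Borel construction $X_{hP}$.

\begin{dfn}
For a prime $p$ and $m\ge1$, let $\Heis(p,m)$ be the group of upper unitriangular $(m+2)\times(m+2)$ matrices over $\F_p$ whose off-diagonal entries vanish outside the first row and last column. This is the extraspecial group $p^{1+2m}_+$. Set $\delta=2$ if $p$ is odd and $\delta=1$ if $p=2$.
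\end{dfn}

\begin{thm}\label{thm:heis}
Let $P=\Heis(p,m)$ act effectively by homeomorphisms on a closed, connected, $\F_p$-orientable $n$-manifold $X$. If $n<\delta p^m$, then the restriction map
\[ H^n_P(X;\F_p)\to H^n(X;\F_p) \]
is zero.
\end{thm}

\begin{rec}\label{rec:monster}
The Monster is simple, so each nontrivial action of it is effective. By \cite{Atlas}, it has subgroups
\[ 2^{1+24}_+,\qquad 3^{1+12}_+,\qquad 5^{1+6}_+,\qquad 7^{1+4}_+,\qquad 13^{1+2}_+. \]
\end{rec}

For a smooth action, the Pontryagin classes visibly extend to the Borel construction. For an action by homeomorphisms, we need the following lemma.

\begin{lem}\label{lem:top}
The map $H^i(\BSTop;\Z_{(13)})\to H^i(\BSO;\Z_{(13)})$ is an isomorphism for $i\le24$.
\end{lem}

\begin{proof}
It suffices to show that $\pi_i(\mathrm{Top}/\mathrm{O})_{(13)}=0$ for $i\le24$. For $i\le4$ this homotopy group has order at most $2$, and for $i\ge5$ it is the group $\Theta_i$ of homotopy spheres \cite{KS}. We use the exact sequence of Kervaire and Milnor \cite{KerMil},
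\[ 0\to\bp_{i+1}\to\Theta_i\to\operatorname{coker}(J)_i. \]
The first $13$-torsion in $\operatorname{coker}(J)$ lies in degree $310$. The group $\bp_{i+1}$ has order at most $2$ unless $i+1=4k$. In that case, the odd part of its order is $2^{2k-1}-1$ times the numerator of $|B_{2k}|/4k$. For $k=2,\dots,6$ these numbers are
\[ 7,\qquad 31,\qquad 127,\qquad 7\cdot73,\qquad 23\cdot89\cdot691. \]
None is divisible by $13$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} from Theorem~\ref{thm:heis}]
Restrict the action to $P=\Heis(13,1)\subset\M$. This action is effective, and it preserves orientation since $|P|$ is odd. The vertical tangent microbundle of $X_{hP}\to BP$ is classified by a map $X_{hP}\to\BSTop$, whose restriction to the fiber classifies the stable tangent bundle of $X$.

By Lemma~\ref{lem:top}, every monomial of degree $24$ in the Pontryagin classes of $X$ therefore extends, modulo $13$, to $H^{24}_P(X;\F_{13})$. As $24<26$, Theorem~\ref{thm:heis} shows that all Pontryagin numbers of $X$ are divisible by $13$. The remaining claims follow from Proposition~\ref{prop:integral} and Corollary~\ref{cor:unit}.
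\end{proof}

Combining Theorem~\ref{thm:main} with \eqref{eq:leech} and the divisibility of $\Ah(X,T_\CC)$ by $24$, we obtain:

\begin{cor}
If $\M$ acts nontrivially on a closed, connected string $24$-manifold $X$, then
\[ \phi_W(X)\equiv\Ah(X)\,\vartheta \pmod{312}. \]
\end{cor}

\section{A localization argument}\label{sec:loc}

The goal of this section is to prove Theorem~\ref{thm:heis}. We localize to the fixed points of a maximal elementary abelian subgroup. The rest of the group permutes the local contributions, and the sum over each orbit turns out to have negative degree in a suitable variable.

\begin{cnv}
In this section, cohomology is sheaf cohomology with coefficients in $\F_p$. A \emph{cohomology manifold} is a compact, connected, orientable $\F_p$-cohomology manifold without boundary.

For an elementary abelian $p$-group $A$, let $R_A$ be the quotient of $H^*(BA)$ by its nilradical. This is the symmetric algebra on the character group $A^*$, placed in degree $\delta$. If $A$ acts trivially on $D$, we map $H^*_A(D)=H^*(D)\otimes H^*(BA)$ to $H^*(D)\otimes R_A$ without changing notation.
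\end{cnv}

\begin{rec}\label{rec:smith}
We use the following facts from Smith theory; see \cite{Borel} and \cite[Section 5.3]{AP}. Let $A$ be an elementary abelian $p$-group acting on a cohomology manifold $M$.
\begin{enumerate}
\item The fixed set $M^A$ has finitely many components, each a cohomology manifold. A component other than $M$ has positive codimension, divisible by $\delta$.
\item If a $p$-group $\Gamma$ acts on $M$ and preserves a cohomology manifold $F\subset M$ of codimension $c$, then a choice of orientations determines an Euler class $e(F,M)\in H^c_\Gamma(F)$. It is the restriction of the unique equivariant Thom class, and is natural in $\Gamma$. For invariant $D\subset F\subset M$, we have $e(D,M)=e(F,M)|_D\cdot e(D,F)$.
\item For each component $D$ of $M^A$, the class $e(D,M)$ is invertible in $H^*(D)\otimes\operatorname{Frac}(R_A)$. For $\alpha\in H^*_A(M)$, we have the integration formula
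\[ \int_M\alpha=\sum_D\int_D\frac{\alpha|_D}{e(D,M)}\in\operatorname{Frac}(R_A). \]
\end{enumerate}
\end{rec}

We now fix notation. Let $Z$ be the center of $P=\Heis(p,m)$, and let $A$ be the subgroup given by the last column. It is normal and elementary abelian of rank $m+1$, and it contains $Z$. Set $W=(A/Z)^*\subset A^*$, and choose $t\in A^*$ which is nontrivial on $Z$. Then
\[ \operatorname{Frac}(R_A)=K(t),\qquad K=\operatorname{Frac}(R_{A/Z}). \]
Under conjugation, $P/A$ fixes $K$ and acts on $t$ through all translations $t\mapsto t+w$ with $w\in W$. We use this to identify $P/A$ with $W$. The \emph{degree} of a rational function is the degree of its numerator minus that of its denominator.

Let $X$ be as in Theorem~\ref{thm:heis}, and let $\alpha\in H^n_P(X)$. For each component $D$ of $X^A$, set
\[ f_D=\int_D\frac{\alpha|_D}{e(D,X)}\in K(t). \]
This does not depend on the orientation of $D$. The group $W=P/A$ permutes the components $D$. Since $\alpha$ is restricted from $P$ and $P$ preserves the $\F_p$-orientation of $X$, the assignment $D\mapsto f_D$ is $W$-equivariant.

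\begin{lem}\label{lem:degree}
Let $D$ be a component of $X^A$, and let its stabilizer $W_D\subset W$ have order $p^r$. Then $r<m$, and $f_D$ has degree less than $p^m-p^r$ in $t$.
\end{lem}

\begin{proof}
Let $F$ be the component of $X^Z$ containing $D$. It is preserved by $A$. Since $Z$ acts nontrivially, $F$ has positive codimension, say $\delta b$. We factor
\[ e(D,X)=e_1e_2,\qquad e_1=e(F,X)|_D,\qquad e_2=e(D,F). \]

The group $A$ acts on $F$ through $A/Z$, and $D$ is a component of the fixed set of this action. Hence $e_2$ is a unit of $H^*(D)\otimes K$, and does not involve $t$.

The class $e_1$ has cohomological degree $\delta b$. It is therefore a polynomial in $t$ of degree at most $b$, and its $t^b$-coefficient lies in $H^0(D)=\F_p$. This coefficient can be read off by restricting to the subgroup $Z$ and to a point of $D$. It is nonzero, by Recollection~\ref{rec:smith}(3) applied to $Z$. Expanding in powers of $t^{-1}$, we see that $e_1^{-1}$ has degree $-b$. Since $\alpha|_D$ has degree at most $n/\delta$ in $t$, we obtain
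\begin{equation}\label{eq:deg}
\deg_t f_D\le n/\delta-b<p^m-b.
\end{equation}

It remains to bound $b$ from below. The preimage of $W_D$ in $P$ preserves both $D$ and $F$. Restricting $e_1$ to a point of $D$ gives a polynomial in $K[t]$ of degree exactly $b$. It does not depend on the point, because $D$ is connected. It is therefore invariant under the translations by $W_D$. These permute its roots freely and preserve their multiplicities, so $p^r$ divides $b$. Thus
\[ p^r\le b\le n/\delta<p^m. \]
Together with \eqref{eq:deg}, this proves both claims.
\end{proof}

\begin{lem}\label{lem:trace}
Let $U\subset K$ be a finite additive subgroup of order $q>1$. If $f\in K(s)$ has degree less than $q-1$, then $\sum_{u\in U}f(s+u)$ is zero or has negative degree.
\end{lem}

\begin{proof}
The polynomial $\Phi(s)=\prod_{u\in U}(s-u)$ is additive, so its derivative is constant. Hence
\[ \sum_{l\ge0}\Big(\sum_{u\in U}u^l\Big)s^{-l-1}=\frac{\Phi'(s)}{\Phi(s)} \]
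has degree $-q$, and $\sum_u u^l=0$ for $0\le l\le q-2$. By the binomial theorem, the polynomial part of $f$ contributes zero to the sum. The remaining part of $f$ has negative degree, as do all of its translates.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:heis}]
We must show that $\int_X\alpha=0$ in $\F_p$. By the integration formula, this number is the sum of the $f_D$. We consider one $W$-orbit of components at a time.

Fix $D$, with $|W_D|=p^r$, and put $s=\prod_{w\in W_D}(t+w)$. This is an additive polynomial in $t$ of degree $p^r$, and $K(s)$ is the fixed field of $W_D$ on $K(t)$. Thus $f_D\in K(s)$. By Lemma~\ref{lem:degree}, its degree in $s$ is less than $p^{m-r}-1$.

The quotient $W/W_D$ acts on $s$ by translation through an additive subgroup of $K$ of order $p^{m-r}>1$. By Lemma~\ref{lem:trace}, the contribution of the orbit of $D$ is zero or has negative degree. The same then holds for $\int_X\alpha$. Since this is a constant, it is zero.
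\end{proof}

\section{The case of a general group}\label{sec:general}

In this section, $p$ is odd and all actions are smooth. The lower bound in Theorem~\ref{thm:general} is the following statement.

\begin{prop}\label{prop:lower}
Let a nontrivial $p$-group $P$ act effectively on a closed, connected, oriented $n$-manifold $X$. If $X$ has an equivariant Chern number prime to $p$, then $n\ge2\rdim(P)$.
\end{prop}

We begin with an example showing that the proof cannot proceed by finding a fixed point.

\begin{exm}\label{exm:nofix}
Let $V$ be a faithful $p$-dimensional representation of $\Heis(p,1)$. Let $X$ be the projectivization of $\mathcal{O}(1)\oplus\CC^2$ over $\PP(V)$. The action on $X$ is effective, and it has no fixed points because $\PP(V)$ has none. Write
\[ H^*(X)=\Z[h,\xi]/(h^p,\ \xi^2(\xi+h)). \]
The stable Chern roots are $h$ with multiplicity $p$, together with $\xi,\xi$ and $\xi+h$. The sum of their $(p+1)$-st powers is a polynomial in the Pontryagin classes, and it integrates to $2+p$.
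\end{exm}

The proof of Proposition~\ref{prop:lower} has two steps. We first pass to a manifold on which the central elements of order $p$ act trivially. The index theorem then gives an integer-valued polynomial with many divisible values, and such a polynomial must have large degree.

\subsection{A lemma on integer-valued polynomials}
Write $\nabla g(m)=g(m+1)-g(m)$.

\begin{lem}\label{lem:poly}
Let $g\colon\Z\to\Z$ be a function for which $\nabla^kg$ is a constant $c$ prime to $p$. If $p^a$ divides $g(m)$ for every $m$ prime to $p$, then $p^a$ divides $k+1$.
\end{lem}

\begin{proof}
We may assume that $a\ge1$. Regard $g$ as the linear functional on $\Z[x^{\pm1}]$ sending $x^m$ to $g(m)$. With $y=x-1$, we have $g(xy^k)=c$ and $g(xy^{k+1})=0$. Put
\[ u=x^p-1=y^p+p\theta, \]
so that $\theta$ is the sum of $x^{p-1}$ and an integral combination of $x,\dots,x^{p-2}$. Let $\Lambda$ be the span of the $x^m$ with $m$ prime to $p$. Then $u\Lambda\subset\Lambda$ and $g(\Lambda)\subset p^a\Z$.

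Suppose that $k=pi+l$ with $0\le l\le p-2$. Then $xy^lu^i$ lies in $\Lambda$ and is congruent to $xy^k$ modulo $p$. This gives $p\mid c$, a contradiction. Hence $k+1=pi$ for some $i\ge1$.

The difference $x\theta-xy^{p-1}$ lies in $\Lambda$, so
\[ g(x\theta u^{i-1})\equiv g(xy^{p-1}u^{i-1})\equiv g(xy^k)=c\pmod p. \]
Now apply $g$ to $xy^{k+1}=x(u-p\theta)^i$. We obtain
\[ 0=g(xu^i)-pi\,g(x\theta u^{i-1})+\sum_{l\ge2}\binom il(-p)^l\,g(x\theta^lu^{i-l}). \]
For $l\ge2$, we have $\binom il p^l=pi\binom{i-1}{l-1}p^{l-1}/l$, and $p^{l-1}/l\in p\Z_{(p)}$ because $p$ is odd. It follows that $g(xu^i)$ is $pi=k+1$ times a unit of $\Z_{(p)}$. Since $xu^i\in\Lambda$, we conclude that $p^a\mid k+1$.
\end{proof}

\subsection{The lower bound}
Let $C$ be the subgroup of central elements of $P$ of order dividing $p$, and let $r$ be its rank. Every nontrivial normal subgroup of $P$ meets $C$ nontrivially. Hence a representation of $P$ is faithful as soon as its restriction to $C$ is.

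We say that a representation or an equivariant bundle has \emph{weight} $\chi\in C^*$ if $C$ acts on it through $\chi$. Let $d(\chi)$ be the least dimension of an irreducible representation of weight $\chi$. Irreducible representations of $P$ have $p$-power dimension. Thus $d(\chi)$ is a power of $p$, and it divides the dimension of every representation of weight $\chi$.

\begin{lem}\label{lem:Y}
Under the hypotheses of Proposition~\ref{prop:lower}, there is a closed, connected, oriented $P$-manifold $Y$ with the following properties:
\begin{enumerate}
\item $C$ acts trivially on $Y$, and $\dim Y\le n-2r$;
\item $Y$ carries an equivariant line bundle of every weight;
\item $Y$ has an equivariant Chern number prime to $p$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose one character from each inverse pair of nontrivial characters of $C$. The normal bundle of $X^C$ then splits as a sum of complex bundles $N_\chi$ of the chosen weights, and this orients $X^C$. Any equivariant complex bundle on $X$ likewise splits into weight summands over $X^C$. Since $C$ is central, $P$ preserves all of these structures.

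Apply the integration formula for $C$ to a product of equivariant Chern classes whose integral is prime to $p$. The contribution of a component $F$ of $X^C$ is a linear combination, over $\operatorname{Frac}(R_C)$, of the mod $p$ Chern numbers of the weight summands on $F$. Components in the same $P$-orbit make equal contributions, so orbits with more than one element contribute zero. Hence some component $F$ is preserved by $P$ and has an equivariant Chern number prime to $p$.

As $X$ is connected and the action is effective, $C$ acts faithfully on the tangent space at a point of $F$. We may therefore choose $r$ nonzero bundles $N_\chi$ on $F$ whose weights form a basis of $C^*$. Let $Y$ be the fiber product over $F$ of their projectivizations.

Property (1) holds because $C$ acts by scalars on each $N_\chi$, and each projectivization has fibers of complex dimension one less than the rank. Tensor products of the tautological line bundles and their duals give (2). For (3), pull back the class from $F$ and multiply it by the top fiberwise powers of the tautological first Chern classes.
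\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Following \cite{KM}, choose a basis $\chi_1,\dots,\chi_r$ of $C^*$ inductively, with $\chi_i$ minimizing $d$ among the characters outside $\langle\chi_1,\dots,\chi_{i-1}\rangle$. Put $d_i=d(\chi_i)$. A sum of representations of weights $\chi_1,\dots,\chi_r$ is faithful, so $\rdim(P)\le\sum d_i$. For $m\in\Z^r$, write $\chi^m=\prod\chi_i^{m_i}$. The choice of basis gives
\begin{equation}\label{eq:greedy}
p\nmid m_i\quad\Longrightarrow\quad d_i\mid d(\chi^m).
\end{equation}

Let $Y$ be as in Lemma~\ref{lem:Y}. Its dimension is even by (3), say $2k$. Choose equivariant line bundles $L_i$ of weight $\chi_i$, and set $h_i=c_1(L_i)$ and $L^m=\bigotimes L_i^{m_i}$.

Every equivariant bundle on $Y$ is a sum of bundles $E\otimes L^m$ with $E$ of trivial weight. Its Chern classes are thus integral polynomials in the $h_i$ and the Chern classes of such $E$. By (3), there are a monomial $\beta$ in the Chern classes of bundles of trivial weight, and a multi-index $J$, for which
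\[ \int_Y\beta\,h^J\not\equiv0\pmod p. \]
In particular, $\beta$ has degree $2(k-|J|)$.

The $K$-theory class $\gamma^l(E-\operatorname{rk}E)$ is an integral combination of exterior powers of $E$. Its Chern character is $c_l(E)$ plus terms of higher degree. Taking products, we obtain a virtual equivariant bundle $\mathcal{E}$ of trivial weight such that $\ch(\mathcal{E})$ is $\beta$ plus terms of higher degree.

Let $f(m)$ be the index of the signature operator of $Y$ twisted by $\mathcal{E}\otimes L^m$. By the Atiyah--Singer theorem \cite{AS},
\[ f(m)=\int_Y\ch(\mathcal{E})\,e^{m_1h_1+\dots+m_rh_r}\prod_{l=1}^k\frac{x_l}{\tanh(x_l/2)}, \]
where the $\pm x_l$ are the formal Chern roots of $TY\otimes\CC$. Since $C$ acts trivially on $Y$, the equivariant index is a difference of representations of weight $\chi^m$. Hence $d(\chi^m)$ divides $f(m)$.

The difference operator $\nabla_i$ in the $i$-th variable multiplies the integrand by $e^{h_i}-1$. For degree reasons, it follows that
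\[ \nabla_1^{J_1}\cdots\nabla_r^{J_r}f=2^k\int_Y\beta\,h^J, \]
which is a constant prime to $p$.

Fix $i$. Apply $\prod_{l\ne i}\nabla_l^{J_l}$ to $f$, and then set every variable except $m_i$ equal to zero. The resulting function $g(m_i)$ is an integral combination of values of $f$ at points with $i$-th coordinate $m_i$. By \eqref{eq:greedy}, it is divisible by $d_i$ whenever $p\nmid m_i$. Moreover, $\nabla^{J_i}g$ is a constant prime to $p$. Lemma~\ref{lem:poly} now gives $d_i\mid J_i+1$. We conclude that
\[ \rdim(P)\le\sum_i d_i\le|J|+r\le k+r\le n/2. \qedhere \]
\end{proof}

\subsection{Realization}
To attain the bound, we use a standard construction.

\begin{lem}\label{lem:induce}
Let $H\subset G$ act effectively, preserving orientation, on a closed, connected, oriented manifold $X_0$ of dimension at least $2$. Then $G$ acts effectively, preserving orientation, on a closed, connected manifold $X$ which is bordant to $[G:H]$ copies of $X_0$. Each equivariant Chern number of $X_0$, multiplied by $[G:H]$, is an equivariant Chern number of $X$.
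\end{lem}

\begin{proof}
The points of $X_0$ with trivial stabilizer form a nonempty open set. Choose disks $D_g,D'_g\subset X_0$, for $g\in G$, all of whose $H$-translates are disjoint. In $G\times_HX_0$, join $aD_g$ to $agD'_g$ by an oriented $1$-handle for all $a,g\in G$. The result $X$ of these surgeries is connected. The action on it is effective, since $G$ permutes the handles freely.

A bundle induced from $X_0$ extends equivariantly over the handles once we choose trivializations over the $D_g$ and $D'_g$. The trace of the surgeries is then a bordism of manifolds with bundles.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
The lower bound follows by restricting to $P$ and applying Proposition~\ref{prop:lower}. Conversely, let $V$ be a faithful representation of $P$ of dimension $d=\rdim(P)$. The action on $\PP(V\oplus\CC)$ is effective, and the equivariant bundle $\mathcal{O}(1)$ satisfies $\int c_1^d=1$. Lemma~\ref{lem:induce} gives a $G$-manifold of dimension $2d$ with equivariant Chern number $[G:P]$, which is prime to $p$.
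\end{proof}

\begin{exm}
The congruence in Theorem~\ref{thm:main} cannot be improved to the divisibility of $\Ah(X)$ by $13$. Let $X_0\subset\CC\PP^{13}$ be the Fermat hypersurface of degree $13$. The group $\Heis(13,1)$ acts effectively on $X_0$, by cyclically permuting the first thirteen coordinates and scaling them by roots of unity. The Hilbert polynomial of $X_0$ is
\[ \binom{m+13}{13}-\binom{m}{13}, \]
which is congruent to $1$ modulo $13$ for all $m\in\Z_{13}$. Its value at $m=-1/2$ is $\Ah(X_0)$. By Lemma~\ref{lem:induce}, the Monster acts effectively on a connected, oriented $24$-manifold whose $\Ah$-genus is a $13$-adic unit.
\end{exm}

\section{Further applications}\label{sec:app}

\subsection{The Monster in other dimensions}
The remaining subgroups in Recollection~\ref{rec:monster} constrain Monster actions far beyond dimension $24$.

\begin{thm}
Let $\M$ act nontrivially on a smooth, closed, connected $n$-manifold $X$.
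\begin{enumerate}
\item If the action is by homeomorphisms and $n<4096$, then $X$ is the boundary of a compact manifold.
\item If the action is smooth and $X$ is oriented, then all Pontryagin numbers of $X$ are divisible by $3$ when $n<1458$, by $5$ when $n<250$, and by $7$ when $n<98$.
\end{enumerate}
\end{thm}

\begin{proof}
For (1), take $P=\Heis(2,12)$. The Stiefel--Whitney classes of the vertical tangent microbundle extend those of $X$ to $X_{hP}$. By Theorem~\ref{thm:heis}, all Stiefel--Whitney numbers of $X$ vanish, so $X$ bounds by Thom's theorem. For (2), apply Proposition~\ref{prop:lower} to $\Heis(3,6)$, $\Heis(5,3)$ and $\Heis(7,2)$, using that $\rdim\Heis(p,m)=p^m$.
\end{proof}

\subsection{Symmetries of prize manifolds and highly connected manifolds}
A nonabelian $p$-group has $\rdim\ge p$, while for an abelian $p$-group $\rdim$ is the rank. Proposition~\ref{prop:lower} therefore has the following consequence, in which the Betti numbers play no role.

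\begin{cor}\label{cor:abelian}
Let $X$ be a closed, connected, oriented $2n$-manifold with a Pontryagin number prime to $p$, where $p>n$ is odd. Then every finite $p$-group of diffeomorphisms of $X$ is abelian of rank at most $n$.
\end{cor}

This applies to every prize manifold and every $p\ge13$. For $p=13$ we use Corollary~\ref{cor:unit}. For $p\ge17$ the $\Ah$-genus in dimension $24$ is a $p$-integral combination of Pontryagin numbers, and it equals $1$.

It also applies to the manifolds classified in \cite{BS}. Let $X$ be a closed $(n-1)$-connected $2n$-manifold with $n=4k$, and let $\chi$ be Wall's middle-dimensional homology class, recalled in \cite[Section 2]{BS}. Up to a power of $2$, the Pontryagin number $p_k^2$ is $((2k-1)!)^2\chi^2$. Thus the conclusion of Corollary~\ref{cor:abelian} holds for every prime $p>n$ not dividing $\chi^2$.

\end{document}
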